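# The density problem in finite-dimensional normed spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Marstrand's density theorem holds for every norm on $\mathbb R^d$, and that Preiss's density theorem fails for some norm on some $\mathbb R^d$. We also identify the missing hypothesis. For any norm, a measure with positive finite $n$-density is rectifiable if and only if, almost everywhere, its tangent measures have $(n-1)$-connected supports. This follows from a topological rectifiability criterion in metric spaces, which we prove by Bate's method of gluing tangents.

## 1. Introduction

Balls are closed. Call a nonzero Radon measure $\mu$ *$s$-regular* if
$$\lim_{r\to0} r^{-s}\mu(B(x,r))\ \text{ exists in }(0,\infty)\quad\text{for }\mu\text{-a.e. }x .$$
Call it *$n$-rectifiable* if it is concentrated on countably many Lipschitz images of subsets of $\mathbb R^n$.

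For the Euclidean norm, Marstrand [Mar] proved that $s$ must be an integer, and Preiss [P] proved that $\mu$ must be $s$-rectifiable. The hypothesis depends on the shape of the balls, while the conclusions do not. The *density problem for norms* asks whether the two theorems hold for every norm on $\mathbb R^d$; see [L1, M2, DM].

### Previous results

* Integrality of $s$ was proved by Lorent [L2] for polytope norms when $s\le 2$, and by Del Nin and Merlo [DM] for all norms on $\mathbb R^2$.
* Lorent [L1] proved rectifiability of locally $2$-uniform measures in $\ell_\infty^3$. Wilson [Wi] treated strictly convex norms under the stronger hypothesis of Hausdorff density one.
* In abstract metric spaces both theorems fail, as snowflaked lines show. Bate [B3] classified the $1$-uniform metric measure spaces and found a purely $2$-unrectifiable metric space of Hausdorff density one.
* Bate [B1] proved that a metric space with finite $\mathcal H^n$ measure and positive lower density is rectifiable if its tangent spaces are bi-Lipschitz to $\mathbb R^n$, with a constant depending on the point. For $n=1$, Bate and Valentine [BV] showed that connected tangents suffice.

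### New results

**Theorem A.** *Let $\mu$ be $s$-regular for an arbitrary norm on $\mathbb R^d$, with $s>0$. Then $s$ is an integer. Moreover, at $\mu$-a.e. point some tangent measure is a multiple of Lebesgue measure on an $s$-plane.*

**Theorem B.** *There are integers $0<n<d$, a norm on $\mathbb R^d$ and a nonzero compactly supported Radon measure $\mu$ such that*
$$\lim_{r\to0}r^{-n}\mu(B(x,r))=1\quad\text{for }\mu\text{-a.e. }x,$$
*but every $n$-rectifiable set is $\mu$-null.*

In a metric space we use Bate's tangent measures [B1, §5]. They are the limits of $(X,d/r_j,\mu/\mu(B(x,r_j)),x)$ as $r_j\to0$, in the sense of weak* convergence after isometric embedding into a common pointed space. Their supports are the *tangent spaces*. In a finite-dimensional normed space they are isometric copies of the usual tangent measures. A space is *$(n-1)$-connected* if it is path connected and $\pi_i=0$ for $1\le i\le n-1$.

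**Theorem C.** *Let $n\ge1$. Let $\mu$ be a Borel measure on a complete separable metric space, finite on balls, with positive lower and finite upper $n$-density almost everywhere. The following are equivalent.*

1. *$\mu$ is $n$-rectifiable.*
2. *At $\mu$-a.e. point, all tangent spaces are homeomorphic to $\mathbb R^n$.*
3. *At $\mu$-a.e. point, all tangent spaces are $(n-1)$-connected and at least one has topological dimension at least $n$.*

Theorem A supplies the $n$-dimensional tangent required in (3). This gives the form of Preiss's theorem that holds for all norms.

**Corollary D.** *For any norm on $\mathbb R^d$ and $n\ge1$, an $n$-regular measure is $n$-rectifiable if and only if, at almost every point, all its tangent measures have $(n-1)$-connected support.*

The key idea of [B1] is to glue approximate tangents, across all scales, into a continuous surface whose holes have small Hausdorff content. A Lipschitz perturbation theorem then rules out pure unrectifiability. We show that the gluing needs only connectivity, with no parametrisation or quantitative hypothesis. This reduces the density problem to finding one flat tangent and deciding whether connectivity can fail. Theorems A and B answer these two questions.

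The three proofs can be read independently. The dimension in Theorem B is large, and we do not decide Preiss's theorem for particular norms such as $\ell_p^d$.

## 2. Proof of Theorem A

We use the following theorem of Preiss [M1, Theorem 14.16], which does not involve the norm.

**(T)** *Let $\mu$ be a Radon measure on $\mathbb R^d$. For $\mu$-a.e. $x$, if $\nu\in\operatorname{Tan}(\mu,x)$ and $y\in\operatorname{spt}\nu$, then the translate of $\nu$ by $-y$ lies in $\operatorname{Tan}(\mu,x)$, and $\operatorname{Tan}(\nu,y)\subset\operatorname{Tan}(\mu,x)$.*

Fix such an $x$ at which the density exists in $(0,\infty)$. Then $\operatorname{Tan}(\mu,x)$ is nonempty. By (T), each $\nu$ in it satisfies $\nu(B(y,r))=c_yr^s$ for $y\in\operatorname{spt}\nu$ and $r>0$. Letting $r\to\infty$ shows that $c_y$ does not depend on $y$.

**An extremal tangent.** Let $V(\nu)$ be the span of $\operatorname{spt}\nu$. Let $W(\nu)\subset V(\nu)$ be the largest subspace whose translations preserve $\nu$. Passing to a tangent of $\nu$ can only shrink $V$ and enlarge $W$.

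Choose $\nu\in\operatorname{Tan}(\mu,x)$ minimising $\dim V(\nu)-\dim W(\nu)$. By (T), every tangent of $\nu$ at a point of its support has the same spaces $V$ and $W$. From now on we work in $V$ and normalise so that $c_y=1$. For $y\in\operatorname{spt}\nu$, let $\nu_{y,r}$ be $r^{-s}$ times the image of $\nu$ under $z\mapsto(z-y)/r$.

Let $\xi(z)\in V^*$ be the subgradient of the norm at $z$ of least Euclidean length. The map $\xi$ is odd, bounded and Borel, and $\xi(z)z=\|z\|$. Put
$$f(t)=(1-t)_+^2,\qquad \psi(z)=f(\|z\|),\qquad p(z)=f'(\|z\|)\,\xi(z).$$
Since $f'\le0$, $f'$ is $2$-Lipschitz and $\|z+h\|\ge\|z\|+\xi(z)h$, we have
$$\psi(z+h)\le\psi(z)+p(z)h+\|h\|^2. \tag{2.1}$$
The number $c=\int\psi\,d\nu_{y,r}>0$ is independent of $y$ and $r$.

**A vanishing first variation.** Set $b_r(y)=\int p\,d\nu_{y,r}$. Suppose that $y'\in\operatorname{spt}\nu$ and that $h=(y'-y)/r$ has norm at most $1$. Then $\int\psi(z-h)\,d\nu_{y,r}(z)=c$. Integrating (2.1), with $-h$ in place of $h$, over $B(0,2)$ gives
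$$b_r(y)h\le 2^s\|h\|^2 .$$
Hence every tangent of $\nu$ at $y$ is supported in $\{h:b_r(y)h\le0\}$.

Apply (T) to $\nu$. For $\nu$-a.e. $y$, if $h$ lies in the support of a tangent at $y$, then $-h$ lies in the support of another. So these supports lie in $\ker b_r(y)$. They span $V$, and therefore
$$b_r(y)=0\quad\text{for }\nu\text{-a.e. }y. \tag{2.2}$$

**A projection of trace $s$.** Define uniformly bounded linear maps $L_r(y):V\to V$ by
$$L_r(y)v=-\int (p(z)v)\,z\,d\nu_{y,r}(z).$$
Their trace is $-\int_0^1f'(t)\,t\,d(t^s)=sc$.

Let $v\in W$. The measure $\nu_{y,r}$ is invariant under translation along $v$, and $p(z)v=\partial_v\psi(z)$ at almost every point of each line parallel to $v$. Integration by parts on these lines gives $L_r(y)v=cv$.

Now let $v\in V$ and $\varphi\in C_c^\infty(V)$. Since $p$ is odd, (2.2) gives
$$\iint(\varphi(y')-\varphi(y))\;p\Big(\frac{y'-y}r\Big)v\;d\nu(y')\,d\nu(y)=-2r^s\int\varphi\; b_rv\,d\nu=0 .$$
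Dividing by $r^{s+1}$ and expanding $\varphi$, we get $\int D\varphi(y)[L_r(y)v]\,d\nu(y)=O(r)$.

Let $L$ be a weak* limit of $L_r$ in $L^\infty(\nu)$ along a sequence $r\to0$. Almost everywhere, $\operatorname{tr}L=sc$ and $L|_W=c\,\mathrm{Id}$. Also $\int D\varphi[Lv]\,d\nu=0$ for all $\varphi$ and $v$.

We blow up this identity at a Lebesgue point $y$ of $L$, as in Allard's rectifiability theorem. For $\nu'\in\operatorname{Tan}(\nu,y)$ we obtain $\int D\varphi[L(y)v]\,d\nu'=0$ for all $\varphi$. Thus $L(y)v\in W(\nu')=W$ for every $v$. So $L(y)/c$ is a projection onto $W$, and
$$s=\operatorname{tr}(L(y)/c)=\dim W .$$

Finally, $\nu$ is the product of Lebesgue measure on $W$ and a measure $\nu''$ on a complement. Since $\nu(B(y,r))=r^{\dim W}$, every point of $\operatorname{spt}\nu''$ is an atom, with mass bounded below. Hence $\operatorname{spt}\nu''$ is discrete, and the tangents of $\nu$ at $0$ are multiples of Lebesgue measure on $W$. By (T) they belong to $\operatorname{Tan}(\mu,x)$. ∎

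## 3. Proof of Theorem B

A planar lattice of small $2$-spheres looks like a plane at both very large and very small scales, with different densities. We show that a smoothed density passes monotonically between these two values. We then cancel its variation exactly, by taking a product with a discrete cube. Iterating over infinitely many scales gives the example.

The local uniformity of the $2$-sphere is also exploited in [KP]. The cube is modelled on Bate's dyadic $1$-uniform space [B3].

### 3.1. From kernels to norms

Call a continuous even function $A:\mathbb R^k\to[0,1]$ with $A(0)=1$ *admissible* if its support is compact and convex and $A^{1/N}$ is concave on it for some integer $N\ge1$. Positive integer powers and tensor products of admissible functions are admissible, because weighted geometric means of nonnegative concave functions are concave.

For such $A$ and $N$, the set
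$$\{(y,v)\in\operatorname{spt}A\times\mathbb R^N:\ \|v\|_\infty\le A(y)^{1/N}\}$$
is the unit ball of a norm on $\mathbb R^{k+N}$. For this norm and any Radon measure $\sigma$ on $\mathbb R^k$,
$$(\sigma\times\mathcal L^N)\big(B((x,v),r)\big)=(2r)^N\int A\Big(\frac{y-x}r\Big)d\sigma(y). \tag{3.1}$$

### 3.2. A lattice of spheres

Write $|\cdot|$ for Euclidean length. Put $a(t)=(1-t)_+^6$, and define the admissible function
$$A_0(z,w)=a(\max\{|z|,|w|\}),\qquad (z,w)\in\mathbb R^3\times\mathbb R^3 .$$
Balls in $\mathbb R^3\times\mathbb R^3$ will refer to this maximum norm.

Let $j$ be a large integer. Define $\delta<1$ by $\pi\delta^2=2^{-j}$, and put $\Lambda=1/\delta$. Let $S\subset\mathbb R^3$ be the sphere of diameter $\delta$ centred at $0$. By Archimedes' theorem, the part of $S$ within distance $t$ of a point of $S$ has area $\pi\min\{t,\delta\}^2$.

Let $\nu_0$ be the product of counting measure on $\mathbb Z^2\subset\mathbb R^3$ and normalised area on $S$. A ball of radius $t$ centred on $\operatorname{spt}\nu_0$ has measure
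$$V(t)=G(t)\min\{t/\delta,1\}^2,\qquad G(t)=\#\{k\in\mathbb Z^2:|k|\le t\}.$$
In particular $V(t)\asymp t^2$. The smoothed density at scale $1/\lambda$ is
$$h(\lambda)=\lambda^2\int_0^1|a'(t)|\,V(t/\lambda)\,dt
=\lambda^2\sum_{k\in\mathbb Z^2\setminus\{0\}}a(\lambda|k|)+\delta^{-2}\int_0^{\lambda\delta}2t\,a(t)\,dt. \tag{3.2}$$
This function is $C^2$ on $(0,\infty)$. It extends continuously to $0$, with $h(0)=\pi\int_0^12t\,a(t)\,dt$. For $\lambda\ge\Lambda$ it equals $2^jh(0)$.

**Lemma 3.1.** *If $j$ is large, then $h'>0$ on $(0,\Lambda)$, and $(\log h)''>0$ near $0$.*

*Proof.* Put $H(\lambda)=\lambda^2\sum_{k\in\mathbb Z^2}a(\lambda|k|)$, and let
$$b_1=2a+ta',\qquad b_2=b_1+tb_1' .$$
Regard $a,b_1,b_2$ as radial functions on $\mathbb R^2$. Then $b_1=\operatorname{div}(za)$ and $b_2=\operatorname{div}(zb_1)-b_1$, so both have integral zero.

The coefficient of $t$ in $b_i(t)$ is $-18i$, and $b_i$ vanishes to order at least $4$ at $t=1$. Therefore $b_i(|z|)-18i\,e^{-|z|}$ belongs to $W^{4,1}(\mathbb R^2)$ for $i=1,2$. The Fourier transform of $e^{-|z|}$ is $2\pi(1+4\pi^2|\xi|^2)^{-3/2}$. It follows that
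$$\widehat b_i(\xi)=c_i|\xi|^{-3}+O(|\xi|^{-4}),\qquad c_i>0.$$
Poisson summation gives
$$\lambda H'(\lambda)=\sum_{\xi\in\mathbb Z^2\setminus\{0\}}\widehat b_1(\xi/\lambda),\qquad
\lambda^2H''(\lambda)=\sum_{\xi\in\mathbb Z^2\setminus\{0\}}\widehat b_2(\xi/\lambda).$$
So $H'\asymp\lambda^2$ and $H''\asymp\lambda$ near $0$.

Next, the standard recursion for radial Fourier transforms gives
$$\widehat b_1(\xi)=-\xi\cdot\nabla\widehat a(\xi)=2\pi|\xi|^2\,\widehat a_4(|\xi|),$$
where $\widehat a_4$ is the transform of $a(|\cdot|)$ on $\mathbb R^4$. By Askey's theorem [We, Theorem 6.20], $(1-|x|)_+^5$ is positive definite on $\mathbb R^4$. Its transform $g$ is thus nonnegative, with $g(0)>0$. Since
$$a(t)=6\int_0^1(1-t/s)_+^5\,s^5\,ds,$$
we get $\widehat a_4(\rho)=6\int_0^1s^9g(s\rho)\,ds>0$. Hence $H'>0$ everywhere, and $H'\ge c\lambda^2$ on $(0,1]$ for some $c>0$.

Finally, $(h-H)'=2\lambda(a(\lambda\delta)-1)=O(\delta\lambda^2)$ and $(h-H)''=O(\delta\lambda)$. For small $\delta$ we conclude that $h'>0$ on $(0,1]$, and that $h''\gtrsim\lambda$ and $(h')^2=O(\lambda^4)$ near $0$. On $[1,\Lambda)$ we have $h'=2\lambda a(\lambda\delta)>0$. ∎

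Fix such a $j$ and put $u=\log(h(\Lambda)/h)$. On $[0,\Lambda]$ it decreases from $j\log2$ to $0$, and $u''<0$ near $0$.

Just to the left of $\Lambda$, (3.2) shows that $u$ is $(\Lambda-\lambda)^7$ times a positive analytic function. Thus $uu''/(u')^2\to6/7$ there. Consequently there is a constant $C_0$ with
$$\frac{u''}{(u')^2}\le\max\Big\{C_0,\frac7{8u}\Big\}\quad\text{on }(0,\Lambda). \tag{3.3}$$

### 3.3. Exact cancellation

**Lemma 3.2.** *Let $m$ be a large integer and $J=jm$. There is an admissible function $\tau$ on $\mathbb R$, with support $[-\Lambda,\Lambda]$, such that*
$$h(\lambda)^m\prod_{l=0}^{J-1}\frac{1+\tau(\lambda)^{2^l}}2=h(0)^m\qquad(\lambda>0). \tag{3.4}$$

*Proof.* Put $q=2^J$ and $\ell(\varphi)=\log\sum_{i=0}^{q-1}e^{-i\varphi}$. On $[0,\infty)$, the function $\ell$ decreases from $\log q=mu(0)$ to $0$. For $0\le\lambda<\Lambda$ define
$$\ell(\varphi(\lambda))=mu(\lambda),\qquad \tau(\lambda)=e^{-\varphi(\lambda)} .$$
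Extend $\tau$ by zero on $[\Lambda,\infty)$, and then evenly. It is continuous, and decreasing on $[0,\Lambda]$. Euler's identity $\prod_{l<J}(1+\tau^{2^l})=\sum_{i<q}\tau^i$ gives (3.4).

It remains to prove admissibility. Let $E=-\ell'$ and $D=\ell''$. These are the mean and variance of the distribution on $\{0,\dots,q-1\}$ with weights proportional to $e^{-i\varphi}$.

The weights are nonincreasing, so this distribution is a mixture of uniform distributions on initial segments. Such a uniform distribution, with mean $\bar x$, has second moment $(4\bar x^2+\bar x)/3$. Jensen's inequality yields
$$D\ge(E^2+E)/3. \tag{3.5}$$

We claim that for large $q$,
$$\ell D/E^2\ge15/16\quad\text{for all }\varphi. \tag{3.6}$$
Where $\ell\ge3$, this follows from (3.5). Where $\ell<3$, we have $t:=e^{-\varphi}\le t_0$ for some $t_0<1$ independent of $q\ge32$. Write $\ell=-\log(1-t)+\log(1-t^q)$. As $q\to\infty$, uniformly on $(0,t_0]$,
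$$\frac\ell t\to\frac{-\log(1-t)}t,\qquad \frac Et\to\frac1{1-t},\qquad \frac Dt\to\frac1{(1-t)^2}.$$
So $\ell D/E^2$ converges uniformly to $-\log(1-t)/t\ge1$. This proves (3.6).

Take $m\ge6C_0$ so large that (3.6) holds. By (3.3), (3.5) and (3.6),
$$\frac{u''}{m(u')^2}\le\max\Big\{\frac16,\frac7{8\ell}\Big\}\le\frac{14}{15}\,\frac D{E^2}.$$
Differentiating $\ell(\varphi)=mu$ gives $E\varphi'=-mu'$ and $D(\varphi')^2-E\varphi''=mu''$. Therefore
$$\frac{\varphi''}{(\varphi')^2}=E\Big(\frac D{E^2}-\frac{u''}{m(u')^2}\Big)\ge\frac D{15E}\ge\frac1{45}.$$
Thus $\tau^{1/45}$ is concave and decreasing on $[0,\Lambda]$. Its even extension is concave on $[-\Lambda,\Lambda]$. ∎

Fix $m$. Our kernel is the admissible function
$$A(x_1,\dots,x_m,f)=\prod_{i=1}^mA_0(x_i)\prod_{l=0}^{J-1}\tau(f_l)^{2^l}
\quad\text{on }(\mathbb R^3\times\mathbb R^3)^m\times\mathbb R^J .$$

### 3.4. The measure

For a finite set $P\subset S$ and $p\in P$, write $G_p(t)=\#\{p'\in P:|p'-p|\le t\}$.

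**Lemma 3.3.** *For each $\eta\in(0,1)$ there is $\theta\in(0,\delta)$ with the following property. For all small $\varepsilon>0$ there is a nonempty finite set $P\subset S$ in which all but a proportion $\eta$ of the points $p$ satisfy*
$$G((1-\eta)t/\varepsilon)\le G_p(t)\le G(t/\varepsilon)\qquad(t\le\theta), \tag{3.7}$$
$$\left|\frac{\varepsilon^2G_p(t)}{\pi\min\{t,\delta\}^2}-1\right|\le\eta\qquad(t\ge\theta). \tag{3.8}$$

We call these points *good*.

*Proof.* Partition $S$ into finitely many small pieces $U$ whose boundaries have zero area. For small enough pieces, orthogonal projection $\pi_U$ onto a tangent plane shrinks distances and areas on $U$ by factors in $[1-\eta/2,1]$. Put a square lattice of mesh $\varepsilon$ in each of these planes. Let $P\cap U$ consist of the points that project to this lattice.

Inequality (3.7) holds at $p\in P\cap U$ whenever $S\cap B(p,\theta)\subset U$ and the disc $B(\pi_Up,\theta)$ lies in $\pi_U(U)$. If $\theta$ is small, and then $\varepsilon$ is small, this excludes at most a proportion $\eta$ of $P$.

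As $\varepsilon\to0$, the measure $\varepsilon^2\sum_{p\in P}\delta_p$ converges weakly to a measure whose density with respect to area lies in $[1-\eta/2,1]$. The limit is absolutely continuous, so the convergence is uniform on spherical caps. This gives (3.8). ∎

For $i\ge0$, apply the lemma with $\eta_i=2^{-i-1}$ to obtain $\theta_i,\varepsilon_i,P_i$. Put
$$\rho_0=1,\qquad\rho_{i+1}=\varepsilon_i\rho_i,\qquad r_{i+1}=\sqrt{\rho_i\rho_{i+1}} .$$
Let $s_l$ be the least distance between distinct points of $\rho_lP_l$. We choose the $\varepsilon_i$ successively, so small that
$$\varepsilon_i\le2^{-i-2},\qquad 2r_{i+1}\le\theta_i\rho_i,\qquad r_{i+1}\le s_l/10\quad(l\le i-1). \tag{3.9}$$
By (3.8), $2^j\varepsilon_i^2\,\#P_i\in[1-\eta_i,1+\eta_i]$. Hence there is $\gamma>0$ such that
$$\prod_{l\le i}(\#P_l)^{-1}=(\gamma+o(1))\,2^{j(i+1)}\rho_{i+1}^2. \tag{3.10}$$

Choose $p_i\in P_i$ and $e_i\in\{0,1\}$ uniformly and independently. Let $\sigma_0$ and $\beta$ be the respective laws of
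$$\Big(\sum_{i\text{ even}}\rho_ip_i,\ \sum_{i\text{ odd}}\rho_ip_i\Big)\in\mathbb R^3\times\mathbb R^3
\qquad\text{and}\qquad\sum_i\rho_ie_i\in\mathbb R .$$

**Lemma 3.4.** *For $\sigma_0$-a.e. $x$, every $f\in\operatorname{spt}\beta$ and $0\le l<J$, the following hold as $i\to\infty$, uniformly for $r\in[r_{i+1},r_i]$:*
$$r^{-2}\int A_0\Big(\frac{y-x}r\Big)d\sigma_0(y)=(\gamma+o(1))\,2^{ji}\,h(\rho_i/r), \tag{3.11}$$
$$\int\tau\Big(\frac{f'-f}r\Big)^{2^l}d\beta(f')=(1+o(1))\,2^{-i}\,\frac{1+\tau(\rho_i/r)^{2^l}}2. \tag{3.12}$$

*Proof.* By Borel–Cantelli, we may assume that all but finitely many digits $p_k$ of $x$ are good. Let $y$ have digits $p'_k$.

If $k$ is the first index of its parity with $p_k'\ne p_k$, then $y$ is at distance at least $s_k-2\rho_{k+2}\ge4s_k/5$ from $x$. By (3.9),
$$y\in B(x,r_i)\quad\Longrightarrow\quad p'_k=p_k\ \text{ for all }k\le i-2. \tag{3.13}$$
When these digits agree, the distance from $x$ to $y$ differs by at most $2\rho_{i+1}$ from
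$$\max\{\rho_{i-1}|p'_{i-1}-p_{i-1}|,\ \rho_i|p'_i-p_i|\}.$$
So for $2\rho_{i+1}<t\le r_i$, the measure $\sigma_0(B(x,t))$ lies between the values at $t\pm2\rho_{i+1}$ of the function
$$t\longmapsto G_{p_{i-1}}(t/\rho_{i-1})\;G_{p_i}(t/\rho_i)\prod_{k\le i}(\#P_k)^{-1}.$$

Suppose also that $t\ge\varepsilon_i^{-1/4}\rho_{i+1}$. The first factor is controlled by (3.7). For the second, (3.7), (3.8) and $G(T)\sim\pi T^2$ give
$$\varepsilon_i^2G_{p_i}(t/\rho_i)=(1+o(1))\,2^{-j}\min\{t/(\rho_i\delta),1\}^2 .$$
Together with (3.10), these give numbers $\kappa_i\to0$ such that, for all such $t$,
$$(1-\kappa_i)V\Big(\frac{(1-\kappa_i)t}{\rho_i}\Big)\le\frac{\sigma_0(B(x,t))}{\gamma2^{ji}\rho_i^2}\le(1+\kappa_i)V\Big(\frac{(1+\kappa_i)t}{\rho_i}\Big). \tag{3.14}$$

The integral in (3.11) equals $\int_0^1|a'(t)|\,\sigma_0(B(x,tr))\,dt$. Estimate (3.14) applies to the radius $tr$ whenever $t\ge\varepsilon_i^{1/4}$. Smaller $t$ contribute $o(2^{ji}r^2)$, by monotonicity and $V(t)\asymp t^2$. The function $\log h$ is uniformly continuous in $\log\lambda$, since it has finite limits at both ends. So (3.11) follows from (3.2).

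In (3.12), the integrand vanishes unless $|f'-f|<\Lambda r$. For large $i$ we have $\Lambda r<\rho_{i-1}/2$, which forces the digits $e_0,\dots,e_{i-1}$ to agree. They agree with probability $2^{-i}$, and in that case
$$|f'-f|=\rho_i|e_i'-e_i|+O(\rho_{i+1}).$$
Since $\rho_{i+1}/r\to0$ and $\tau$ is uniformly continuous, (3.12) follows. ∎

### 3.5. Conclusion

Let $\sigma=\sigma_0^{\otimes m}\times\beta^{\otimes J}$. Multiply $m$ copies of (3.11) by the $J$ instances of (3.12). The factors $2^{jim}$ and $2^{-iJ}$ cancel, so (3.4) gives
$$\lim_{r\to0}r^{-2m}\int A\Big(\frac{y-x}r\Big)d\sigma(y)=(\gamma h(0))^m\quad\text{for }\sigma\text{-a.e. }x .$$
Take the norm associated with $A$ in §3.1, and set $n=2m+N$ and $d=6m+J+N$. By (3.1), a constant multiple $\mu$ of $\sigma\times\mathcal L^N|_{[0,1]^N}$ satisfies $r^{-n}\mu(B(x,r))\to1$ almost everywhere.

Suppose that some $n$-rectifiable set has positive $\mu$-measure. At almost every point of that set, all tangent measures of $\mu$ have the same $n$-plane $\Pi$ as support [M1, Chapters 14 and 16].

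Blow up at the scales $r_i$. By (3.13), the $\mathbb R^3$-coordinates of the same parity as $i$ vary by $O(\rho_i)=o(r_i)$ on the part of $\operatorname{spt}\mu$ within distance $cr_i$ of the point, for a fixed $c>0$. The same is true of the $\mathbb R^J$-coordinates. Using both even and odd $i$, we find $\Pi\subset\{0\}\times\mathbb R^N$. This is impossible because $n>N$. ∎

## 4. Proof of Theorem C

The implication (1)⇒(2) is the consequence of Kirchheim's theorem recorded in [B1, Theorem 1.2], and (2)⇒(3) is clear. For (3)⇒(1) we use the following theorem of Bate.

**Perturbation theorem** [B2, Theorem 1.1]. *Let $X$ be a compact metric space. Let $G\subset X$ be purely $n$-unrectifiable, with $\mathcal H^n(G)<\infty$ and positive lower $n$-density $\mathcal H^n$-almost everywhere. Then every $L$-Lipschitz map $X\to\mathbb R^n$ is a uniform limit of $L$-Lipschitz maps that send $G$ to a Lebesgue null set.*

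Suppose that (3) holds and (1) fails. Embed the space isometrically in $\ell_\infty$. There are a compact purely $n$-unrectifiable set $C$ with $\mu(C)>0$ and a number $\eta>0$ such that
$$\eta r^n\le\mu(B(x,r))\le r^n/\eta\qquad(x\in C,\ 0<r\le\eta). \tag{4.1}$$
On subsets of $C$, the measures $\mu$ and $\mathcal H^n$ are comparable. The Lebesgue density theorem holds for $\mu$, since $\mu$ is asymptotically doubling.

Below, $U_t(W)$ is the open $t$-neighbourhood of $W$ in $\ell_\infty$. Maps from spheres and complexes are continuous, and complexes are finite simplicial complexes.

### 4.1. Blow-ups

Let $\mathcal T(x)$ be the set of pointed Gromov–Hausdorff limits of $(C/r,x/r)$ as $r\to0$. By (4.1), these rescalings are precompact, and $\mathcal T(x)$ is compact and invariant under scaling. Its members are proper and have Hausdorff dimension at most $n$. They therefore have topological dimension at most $n$ [HW, Chapter VII].

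For a.e. $x\in C$, the members of $\mathcal T(x)$ are exactly the tangent spaces of $\mu$ at $x$. Indeed, the rescaled measures are precompact [B1, Proposition 5.3]. Suppose that they converge to $\nu$ at a density point of $C$. Every ball centred on $\operatorname{spt}\nu$ eventually meets the rescaled copies of $C$, because their complements have vanishing mass on bounded sets. Conversely, the lower bound in (4.1) prevents a bounded sequence of points of these copies from staying away from $\operatorname{spt}\nu$. So the copies converge to $\operatorname{spt}\nu$.

For a.e. $x$, the family $\mathcal T(x)$ is also invariant under change of base point [B1, Proposition 5.5]. Call $x\in C$ *typical* if these facts and condition (3) hold at $x$.

We will use one elementary extension fact. Suppose that $K\subset\ell_\infty$ is bounded and that $\chi:K\to\ell_\infty$ changes distances by at most $\varepsilon$. Then the coordinates
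$$T_i(z)=\inf_{a\in K}\big(\chi_i(a)+\|z-a\|\big) \tag{4.2}$$
define a $1$-Lipschitz map $T:\ell_\infty\to\ell_\infty$ with $\|T-\chi\|\le\varepsilon$ on $K$.

### 4.2. Connectivity gives quantitative filling

A *$k$-gauge* is a list of rationals $0<\delta_0\le\dots\le\delta_k=1/4$ and $0=R_0\le\dots\le R_k$. We say that $W\subset\ell_\infty$ *fills at $(x,r)$* for this gauge if, for each $i<k$, every map
$$S^i\to U_{\delta_ir}(W)\cap B(x,(R_i+7)r)$$
extends to a map of the $(i+1)$-ball into $U_{\delta_{i+1}r}(W)\cap B(x,R_{i+1}r)$.

**Lemma 4.1.** *Suppose that $W$ fills at $(x,r)$ for all $x\in G\subset W$. Let $P$ be a complex of dimension at most $k$. Every $f:P\to U_{3r}(G)$ is within $(R_k+4)r$ of a map $g:P\to U_{r/4}(W)$.*

*Proof.* Subdivide $P$ so that the image of each simplex has diameter at most $r$. Send each vertex $v$ to a point $x_v\in G$ within $3r$ of $f(v)$. Adjacent vertices then have images at distance at most $7r$.

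Choose a vertex $v(\Delta)$ of each simplex $\Delta$. By induction on $i$, the filling property lets us extend $g$ over each $i$-simplex $\Delta$ with values in $U_{\delta_ir}(W)\cap B(x_{v(\Delta)},R_ir)$. The distance bound follows. ∎

**Lemma 4.2.** *If $x$ is typical, there is an $n$-gauge for which $C$ fills at $(x,r)$ for all small $r$.*

*Proof.* Write $\mathcal T=\mathcal T(x)$. Neighbourhoods of $\mathcal T$ are taken among pointed proper metric spaces. Statements about such spaces refer to all their isometric embeddings in $\ell_\infty$. Consider two assertions.

* $(\mathrm G_k)$: There is a $k$-gauge such that every $(W,w)$ in some neighbourhood of $\mathcal T$ fills at $(w,1)$.
* $(\mathrm F_k)$: There is an integer $M_k\ge1$ with the following property. For all $\delta\in(0,1)$ and $A>0$ there is $R$ such that, for every $(W,w)$ in some neighbourhood of $\mathcal T$, every map $S^k\to U_\delta(W)\cap B(w,A)$ is null-homotopic in $U_{M_k\delta}(W)\cap B(w,R)$.

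Assertion $(\mathrm G_0)$ is vacuous. Assertions $(\mathrm F_0),\dots,(\mathrm F_{k-1})$ imply $(\mathrm G_k)$: first set $\delta_i=\delta_{i+1}/M_i$, and then choose the $R_i$ in increasing order. Assertion $(\mathrm G_n)$ implies the lemma. It therefore suffices to prove $(\mathrm G_k)\Rightarrow(\mathrm F_k)$ for $k\le n-1$.

Assume $(\mathrm G_k)$. By the invariance of $\mathcal T$, each of its members $Y$ fills at every point and scale. Put $L=R_k+4$. Iterating Lemma 4.1 and summing a geometric series shows the following.

$(*)$ *Every map from a complex of dimension at most $k$ into $U_t(Y)$ is within $Lt$ of a map into $Y$.*

Fix $\delta$, $A$ and $(Y,y)\in\mathcal T$. Let $F$ be a finite $\delta$-net of $K=Y\cap B(y,A+3)$. Let $Q$ be the complex whose simplices are the subsets of $F$ with at most $k+1$ points and diameter at most $8\delta$. The natural affine map $\iota:Q\to\ell_\infty$ has image in $U_{9\delta}(Y)$. By $(*)$, it is within $9L\delta$ of a map $g:Q\to Y$.

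Since $Y$ is $k$-connected and $\dim Q\le k$, the map $g$ is null-homotopic in $Y$. The homotopy has compact image, so it lies in $Y\cap B(y,R')$ for some $R'\ge A+3$.

If $(W,w)$ is close enough to $(Y,y)$, then (4.2) provides a $1$-Lipschitz map $T$ that changes distances on $K$ by at most $\delta$ and satisfies
$$\|Ty-w\|\le\delta,\qquad T(Y\cap B(y,R'))\subset U_\delta(W),\qquad W\cap B(w,A+1)\subset U_\delta(TK).$$

Let $f:S^k\to U_\delta(W)\cap B(w,A)$. Triangulate $S^k$ so that images of simplices have diameter at most $\delta$. For each vertex $v$, choose $\phi(v)\in F$ with $\|f(v)-T\phi(v)\|\le3\delta$. Adjacent vertices have $\phi$-images within $8\delta$, so $\phi$ defines a simplicial map $S^k\to Q$. Moreover,
$$\|f-Tg\phi\|\le(12+9L)\delta .$$
Join $f$ to $Tg\phi$ by the straight-line homotopy, and then use the null-homotopy of $g$. This contracts $f$ inside $U_{(13+9L)\delta}(W)\cap B(w,R'+1)$.

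Covering the compact set $\mathcal T$ by finitely many of these neighbourhoods proves $(\mathrm F_k)$, with $M_k=\lceil13+9L\rceil$. ∎

### 4.3. A surface with small holes

There are only countably many gauges. So there are one $n$-gauge, one $r_0>0$ and a set $G_0\subset C$ of positive outer measure such that $C$ fills at $(x,r)$ for all $x\in G_0$ and $r\le r_0$. Put $G=\overline{G_0}$ and $L=R_n+4$. Then $\mu(G)>0$, and $U_t(G)=U_t(G_0)$ for all $t$.

The next lemma is our version of the surface construction in [B1, §3].

**Lemma 4.3.** *There is a constant $\Gamma$ with the following property. Let $t>0$ be small, let $P$ be a complex of dimension at most $n$, and let $f_0:P\to U_t(G)$. Then there is $f:P\to\ell_\infty$ with $\|f-f_0\|\le2Lt$ and*
$$\mathcal H^n_\infty(f(P)\setminus G)\le\Gamma\,\mu\big(U_{\Gamma t}(f_0(P))\setminus G\big).$$

*Proof.* Put $t_i=2^{-i}t$. Fix a continuous $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

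Given $f_i$, subdivide $P$ so that images of simplices have diameter less than $t_i$. Let $P_i$ be the union of the closed simplices that meet $\{\operatorname{dist}(f_i,G)\le2t_i\}$. Lemma 4.1 gives $g_i:P_i\to U_{t_i/4}(C)$ within $Lt_i$ of $f_i$. Define
$$f_{i+1}=f_i+\chi\big(\operatorname{dist}(f_i,G)/t_i\big)(g_i-f_i)$$
on $P_i$, and $f_{i+1}=f_i$ elsewhere. These maps are continuous. They converge uniformly to a map $f$ with $\|f-f_i\|\le2Lt_i$.

Suppose that $f(p)\notin G$. There is a first $i$ with $\operatorname{dist}(f_{i+1}(p),G)>t_{i+1}$. Then $\operatorname{dist}(f_i(p),G)\le t_i$, so $f_{i+1}(p)=g_i(p)$ lies within $t_i/4$ of some $c\in C$. Writing $d_c=\operatorname{dist}(c,G)$ and $M=4L+1$, we obtain
$$t_i/4<d_c\le Mt,\qquad\|f(p)-c\|\le(L+\tfrac14)t_i\le Md_c .$$

Thus the balls $B(c,Md_c)$ obtained in this way cover $f(P)\setminus G$. Choose a disjoint subfamily whose fivefold enlargements still cover it. The corresponding balls $B(c,d_c/2)$ are disjoint, miss $G$, and lie within $(2L+M^2+M)t$ of $f_0(P)$. By (4.1),
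$$\mathcal H^n_\infty(f(P)\setminus G)\le\sum(10Md_c)^n\le\frac{(20M)^n}\eta\sum\mu(B(c,d_c/2)).$$
The lemma follows. ∎

### 4.4. The contradiction

We combine stable values with the perturbation theorem, as David and Le Donne do in [DL].

Choose a typical density point $x$ of $G$, and $(Y,y)\in\mathcal T(x)$ of topological dimension $n$. Embed $Y$ in $\ell_\infty$. By the countable sum theorem, some compact ball $K\subset Y$ about $y$ has dimension $n$.

By [HW, Theorem VI 2], some continuous map $K\to\mathbb R^n$ has a stable value, meaning a value attained by all sufficiently close continuous maps. After translating and approximating, we obtain a Lipschitz map $h:K\to\mathbb R^n$ and $\vartheta>0$ with this property:

$(**)$ *Every continuous map $K\to\mathbb R^n$ within $\vartheta$ of $h$ has image containing $B(0,\vartheta)$.*

Put $L_1=\sqrt n\operatorname{Lip}(h)$, and fix $\varepsilon>0$ with $(1+L_1(4L+2))\varepsilon<\vartheta$. Since $\dim K\le n$, the nerve of a fine cover gives a complex $P$ of dimension at most $n$ and continuous maps
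$$\kappa:K\to P,\qquad\iota:P\to U_\varepsilon(K),\qquad\text{with }\|\iota\kappa-\mathrm{id}\|<\varepsilon .$$

Because $x$ is a density point of $G$, (4.1) shows that points of $C$ within $O(r)$ of $x$ are within $o(r)$ of $G$. Hence, for a sequence $r\to0$, formula (4.2) gives $1$-Lipschitz maps $T$ that change distances on $K$ by at most $\varepsilon$ and satisfy
$$\|Ty-x/r\|\le\varepsilon,\qquad TK\subset U_\varepsilon(G/r).$$
Apply Lemma 4.3 to $rT\iota$ with $t=2\varepsilon r$, and rescale. We get $f:P\to\ell_\infty$ with $\|f\kappa-T\|\le(4L+1)\varepsilon$ on $K$. Moreover, for some $R$ independent of $r$,
$$\mathcal H^n_\infty\big(f(P)\setminus(G/r)\big)\le\Gamma r^{-n}\mu(B(x,Rr)\setminus G)\longrightarrow0. \tag{4.3}$$

The coordinates $u_i(z)=\inf_{a\in K}(h_i(a)+\operatorname{Lip}(h)\|z-Ta\|)$ define an $L_1$-Lipschitz map $u:\ell_\infty\to\mathbb R^n$ with $|uT-h|\le L_1\varepsilon$ on $K$.

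The set $G$ satisfies the hypotheses of the perturbation theorem, by (4.1) and the Lebesgue density theorem. So there is an $L_1$-Lipschitz map $\tilde u$ on $f(P)\cup(G/r)$, within $\varepsilon$ of $u$, such that $\tilde u(G/r)$ is null.

By the choice of $\varepsilon$, the map $\tilde uf\kappa$ is within $\vartheta$ of $h$. Property $(**)$ now gives
$$\mathcal L^n(B(0,\vartheta))\le\mathcal L^n(\tilde u(f(P)))\le C_nL_1^n\,\mathcal H^n_\infty\big(f(P)\setminus(G/r)\big).$$
For small $r$ this contradicts (4.3). ∎
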